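# Fundamental groups of monotone Lagrangians: rigidity and realization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Damian proved that if the universal cover of an orientable displaceable monotone Lagrangian has no odd homology, then its Novikov homology is torsion and its fundamental group has a nontrivial finite conjugacy class. In $\mathbb C^n$ we weaken the hypothesis to finite-dimensional odd homology, or to essentiality, and strengthen the conclusions to vanishing Novikov homology and infinite centre. We then show that some hypothesis is necessary. For $n\ge7$, every finitely presented group with positive first Betti number is the fundamental group of an orientable monotone Lagrangian in $\mathbb C^n$. For every $n\ge4$, there are such Lagrangians that do not fibre over the circle, which answers a question of Damian.

## 1. Introduction

Throughout, $L$ is a closed connected Lagrangian of dimension $n\ge3$ in a symplectic manifold $M$ that is closed or convex at infinity. We write $\Gamma=\pi_1(L)$, $\Lambda=\mathbb F_2[\Gamma]$, $\widetilde L$ for the universal cover, and $N_L$ for the minimal Maslov number. For a homomorphism $v:\Gamma\to\mathbb R$, the Novikov homology is $H_*(L;v)=H_*(\Lambda_v\otimes_\Lambda C_*(\widetilde L))$, where $\Lambda_v$ is the Novikov completion of $\Lambda$.

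Let $b_{\rm odd},b_{\rm ev}\in\mathbb N\cup\{\infty\}$ be the dimensions of the odd and even parts of $H_*(\widetilde L;\mathbb F_2)$. Let $c:L\to B\Gamma$ be the classifying map. We call $L$ *essential* if $c_*[L]\ne0$ in $H_n(\Gamma;\mathbb F_2)$.

### Previous results

The main theorem of [D2] is the following. Numbering refers to the arXiv version.

**Theorem (Damian, [D2, Thm 1.6]).** *Let $L$ be orientable, monotone and displaceable, with $b_{\rm odd}=0$. Then every $H_*(L;v)$ is $\Lambda$-torsion, and some $g\neq1$ in $\Gamma$ has finitely many conjugates.*

Damian obtains vanishing of Novikov homology when $M$ is exact and the total count of Maslov 2 discs is odd [D2, Thm 1.8]. He asks whether every orientable monotone $L\subset\mathbb C^n$ fibres over the circle [D2, Question 1]. The answer is yes for $n=3$ [D2, EK].

Evans and Kędra [EK] proved that a spin monotone $L\subset\mathbb C^n$ has zero simplicial volume if it is a connected sum of odd-dimensional aspherical manifolds. Without monotonicity, Fukaya [Fu] and Irie [I] found a nontrivial finite conjugacy class for aspherical spin $L\subset \mathbb C^n$, and Li [L1] obtained restrictions when $\pi_2(L)=0$.

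Known monotone examples in $\mathbb C^n$ include products $X\times S^1$ [EK] and bundles over tori [Og]. Polterovich's surgery [P] produces connected sums, but it does not preserve monotonicity in general. Haug [H] constructed monotone examples in $\mathbb{CP}^n$ by antisurgery.

Li has a further preprint [L2] on fundamental groups of Lagrangians in $\mathbb C^n$. I have not been able to consult its text, so I cannot exclude overlap with it. Nothing below depends on it.

### New results

**Theorem A.** *Let $L\subset M$ be orientable, monotone and displaceable.*

1. *Let $M$ be exact, $\omega=d\lambda$, and put $u=[\lambda|_L]$. Suppose that $b_{\rm odd}<\infty$, or $b_{\rm ev}<\infty$, or $L$ is essential. Then $\Gamma$ has a **central** element $z$ with $u(z)>0$ that acts trivially on $H_*(\widetilde L;\mathbb F_2)$. Moreover:*
   - *$(1-z)^{n+1}$ annihilates every $H_*(L;v)$.*
   - *$H_*(L;v)=0$ whenever $v(z)\ne0$, in particular for $v=\pm u$.*
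   - *If $L=L_1\#L_2$, then one summand is a simply connected mod 2 homology sphere.*
2. *Let $M$ be arbitrary. Suppose that $b_{\rm odd}\ne b_{\rm ev}$, or $L$ is essential. Then $N_L=2$, and Damian's conclusions hold with an element $g$ that acts trivially on $H_*(\widetilde L;\mathbb F_2)$.*

Both parts cover Damian's hypothesis. In dimension four, $b_{\rm odd}=\dim H^1_c(\widetilde L;\mathbb F_2)$, so part 1 applies whenever $\Gamma$ has finitely many ends.

**Theorem B.** *Let $L\subset M$ be monotone and displaceable.*

1. *If $L$ is spin, its simplicial volume is zero.*
2. *If $c_*:H_d(L;\mathbb F_2)\to H_d(\Gamma;\mathbb F_2)$ is nonzero, then $N_L\le\max(2,n+1-d)$.*
3. *If $M=\mathbb C^n$, $n\ge6$, $L$ is orientable, $H_*(\widetilde L;\mathbb Z)$ is finitely generated and $\mathrm{Wh}(\Gamma)=0$, then $L$ fibres over the circle.*

Gromov [G1] proved that $b_1(L)>0$ for every closed Lagrangian $L\subset\mathbb C^n$. In high dimensions this is the only restriction on $\Gamma$, even in the monotone case.

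**Theorem C.** *Let $G$ be finitely presented, $u:G\to\mathbb Z$ surjective, $N\ge2$ even and $n\ge3N+1$. There is a closed, stably parallelizable, monotone Lagrangian $L\subset\mathbb C^n$ with $\pi_1(L)=G$ and Maslov class $Nu$.*

*In particular, for $n\ge7$ the fundamental groups of closed orientable monotone Lagrangians in $\mathbb C^n$ are exactly the finitely presented groups with $b_1>0$.*

**Theorem D.** *For all $n\ge4$ and $r\ge1$, the manifold*
$$L_{n,r}=\#^r(S^1\times S^{n-1})\ \#\ \#^r(S^2\times S^{n-2})\ \#\ (S^3\times S^{n-3})$$
*has a monotone Lagrangian embedding in $\mathbb C^n$, and it does not fibre over the circle.*

So Damian's question has a negative answer in every dimension that he left open. For $r\ge2$ the group $\pi_1(L_{n,r})$ is free and nonabelian, so the hypotheses of Theorem A cannot be dropped.

Theorems C and D rest on a surgery (Theorem E, Section 4) that trades a double point for a summand $S^m\times S^{n-m}$ while preserving the Liouville and Maslov classes. Sections 4 and 5 use no Floer theory.

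## 2. Floer-theoretic input

In Sections 2 and 3, $L$ is monotone and displaceable with $N=N_L\ge2$. The field $k$ is $\mathbb F_2$; when $L$ is spin we also allow $k=\mathbb Q$.

For generic $J$, let $\mathcal M$ be the moduli space of $J$-holomorphic Maslov 2 discs with one boundary marked point and with boundary noncontractible in $L$. It is a closed $k$-oriented $n$-manifold, empty if $N>2$, and it is a circle bundle over the unmarked moduli space [D1, EK, FOOO]. The stabilizer of a boundary point in $\mathrm{PSL}_2(\mathbb R)$ is contractible. So we can parametrize the boundary of $y\in\mathcal M$ by a loop $\ell_y$ based at $\mathrm{ev}(y)$, continuously in $y$.

For $g\ne1$ put
$$\widetilde{\mathcal M}_g=\{(y,a): a\in\widetilde L\text{ lies over }\mathrm{ev}(y),\text{ and the lift of }\ell_y\text{ from }a\text{ ends at }ga\}.$$
This is open and closed in the covering $\mathrm{ev}^*\widetilde L$, and the projection $e_g:\widetilde{\mathcal M}_g\to\widetilde L$ is proper. Let $n_g\in k$ be its degree. It is independent of $J$ by the usual cobordism. For $k=\mathbb F_2$ it is Damian's $\#_2^g$.

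**Lemma 2.1.** *Suppose $n_g\ne0$. Then $g$ has finitely many conjugates and acts trivially on $H_*(\widetilde L;k)$. If $M$ is exact, then $u(g)>0$. If $k=\mathbb Q$, then $L$ has zero simplicial volume.*

The arguments for the first and last assertions come from [D2] and [EK].

*Proof.* Deck transformations show that $n_g$ depends only on the conjugacy class of $g$. A generic fibre of $\mathrm{ev}$ is finite, so only finitely many $n_g$ are nonzero. Hence $g$ has finitely many conjugates.

By Poincaré duality, a proper map of nonzero degree is surjective on homology with field coefficients. The lifted loops form a homotopy from $e_g$ to $g\circ e_g$. Hence $g$ acts trivially. In the exact case, $u(g)$ is the area of a Maslov 2 disc.

Let $k=\mathbb Q$. Some component $\mathcal M_0$ of $\mathcal M$ makes a nonzero contribution to $n_g$. All its loops are freely homotopic, so $\deg(\mathrm{ev}|_{\mathcal M_0})$ is this contribution times the number of conjugates of $g$. Thus a circle bundle maps to $L$ with nonzero degree, and the simplicial volume of $L$ vanishes [G2]. ∎

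Call $L$ *unobstructed* over $k$ if $n_g=0$ for all $g\ne1$. This is automatic when $N>2$.

Given a Morse function on $L$, let $B_i$ be the $k$-vector space with basis the triples $(x;a,b)$, where $x$ is a critical point of index $i$ and $a,b\in\widetilde L$ lie over $x$. The group $\Gamma\times\Gamma$ acts freely on this basis. When $M$ is exact, give $(x;a,ga)$ the *weight* $u(g)$.

**Proposition 2.2.** *If $L$ is unobstructed, then for a suitable Morse function there are $\Gamma\times\Gamma$-equivariant maps $d_j:B_i\to B_{i-1+jN}$, $j\ge0$, with the following properties.*

1. *$d_0$ is the Morse differential, each gradient line being lifted from both $a$ and $b$.*
2. *$D=\sum d_j$ satisfies $D^2=0$, and $(B,D)$ is equivariantly contractible.*
3. *If $M$ is exact, $d_j$ changes weights by $jA$ for a constant $A\ne0$.*

*Proof.* This is the Floer complex of $L$ with the local system $k[\Gamma]$ on both sides of the strips. See [D1] and [D2, §2] for the one-sided version, [K, §2] for local systems on both sides, and [FOOO, Ch. 8] for signs. No new moduli spaces are involved, and we only recall the bookkeeping.

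For a nondegenerate Hamiltonian, the generators are the chords that are trivial in $\pi_1(M,L)$, together with lifts of both endpoints. The differential counts rigid strips and lifts their two boundary paths. These lifts are locally constant on moduli spaces and compatible with breaking.

Hence $D^2$ counts only the ends at which a Maslov 2 disc bubbles off a constant strip. A disc of boundary class $g$ changes one of the two lifts by $g^{\pm1}$. For $g\ne1$, such ends count $\pm n_g=0$ on each side. The remaining ends change neither lift and cancel as in ordinary Floer theory. So $D^2=0$.

Continuation maps and their homotopies lift in the same way and give equivariant homotopy equivalences. A displacing Hamiltonian has no chords, so all these complexes are contractible.

For a small extension of a Morse function, the chords are its critical points. By [Oh], $D=\sum_{j\ge 0} d_j$, where $d_0$ is the Morse differential and $d_j$ counts strips that close up to discs of Maslov index $jN$. By Stokes' theorem, such a strip changes the weight by the area of this disc, up to a universal sign. Monotonicity gives (3). ∎

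The quotient $C=B/(1\times\Gamma)$ is Damian's lifted complex. It is $\Gamma$-equivariantly contractible, and $(C,d_0)$ is the Morse complex of $\widetilde L$.

For both $B$ and $C$, filtering $\sum t^jd_j$ by powers of a Laurent variable $t$ gives Oh's spectral sequence. Its first page is the $d_0$-homology, and its differentials are $\partial_r:E^r_i\to E^r_{i-1+rN}$. These are equivariant, and for $B$ in the exact case $\partial_r$ has weight $rA$. By contractibility, $E^r=0$ for large $r$.

## 3. Proofs of Theorems A and B

**Lemma 3.1.** *Suppose $L$ is unobstructed over $k$.*

1. *The map $c_*:H_i(L;k)\to H_i(\Gamma;k)$ vanishes for $i>n+1-N$, in particular for $i=n$.*
2. *If $k=\mathbb F_2$ and $N$ is even, then $b_{\rm odd}=b_{\rm ev}$.*
3. *If $M$ is exact and $H_*(\widetilde L;k)$ is finite-dimensional, then some $g$ with $u(g)\ne0$ has finitely many conjugates.*

*Proof.* (1) Let $(P,\partial)$ be a free $k[\Gamma]$-resolution of $k$, and let $f_0:(C,d_0)\to P$ be a chain map inducing $c_*$. We construct equivariant maps $f_j:C_i\to P_{i+jN}$ satisfying
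$$\partial f_j-f_jd_0=r_j,\qquad r_j:=\sum_{l<j}f_ld_{j-l}.$$

Given $f=f_0+\dots+f_{j-1}$, the map $R=fD-\partial f$ satisfies $\partial R+RD=0$. Its components of degree less than $jN-1$ vanish, and its component of degree $jN-1$ is $r_j$. Thus $\partial r_j+r_jd_0=0$, so $r_j$ is a cycle of degree $jN-1>0$ in $\mathrm{Hom}_\Gamma((C,d_0),P)$. The signs agree because $N$ is even when $k=\mathbb Q$.

Since $C$ is bounded and free, this Hom complex is quasi-isomorphic to $\mathrm{Hom}_\Gamma((C,d_0),k)$, which vanishes in positive degrees. So $f_j$ exists.

Taking coinvariants gives a map $F=\sum f_j:k\otimes_\Gamma C\to\prod_i k\otimes_\Gamma P_i$ with $FD=\partial F$. Let $y\in k\otimes_\Gamma C_i$ be a $d_0$-cycle with $i-1+N>n$. Then $Dy=0$ for degree reasons, so $y=Dy'$ by contractibility. The degree $i$ part of $Fy=\partial Fy'$ says that $f_0y$ is a boundary.

(2) In the spectral sequence of $C$, every $\partial_r$ has odd degree. Since the sequence ends at zero, both $b_{\rm odd}$ and $b_{\rm ev}$ equal $\sum_r\operatorname{rank}\partial_r$.

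(3) For fixed $g$, the triples $(x;a,ga)$ span a $d_0$-subcomplex of $B$, with homology $H^{(g)}\cong H_*(\widetilde L;k)$. Thus $E^1=\bigoplus_gH^{(g)}$, and $(\gamma_0,\gamma_1)\in\Gamma\times\Gamma$ carries $H^{(g)}$ onto $H^{(\gamma_1g\gamma_0^{-1})}$.

Let $\partial_r$ be the first nonzero differential, so that $E^r=E^1$. The summand $H^{(1)}$ generates $E^1$ under $\Gamma\times\Gamma$, so $Y=\partial_rH^{(1)}$ is nonzero. It is finite-dimensional, invariant under the diagonal subgroup, and of weight $rA$.

Consider the set of $g$ for which $Y$ has nonzero projection to $H^{(g)}$. This set is nonempty, finite and invariant under conjugation. Its elements satisfy $u(g)=rA\ne0$. ∎

**Proof of Theorem A.** Take $k=\mathbb F_2$. Orientability makes $N$ even.

Under the hypotheses of part 2, Lemma 3.1(1),(2) shows that some $n_g$ is nonzero. Hence $N=2$ and Lemma 2.1 applies. Damian [D2, Prop. 2.2] shows that all Novikov homologies are $\Lambda$-torsion when some $n_g\neq0$. This proves part 2.

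For part 1, we first find $g$ with finitely many conjugates, with $u(g)>0$, and acting trivially on $H_*(\widetilde L;\mathbb F_2)$. If some $n_g\ne0$, use Lemma 2.1. Otherwise $L$ is not essential by Lemma 3.1(1). So one of $b_{\rm odd},b_{\rm ev}$ is finite, and both are by Lemma 3.1(2). Now $H_*(\widetilde L;\mathbb F_2)$ is a finite group, and a suitable nonzero power of the element from Lemma 3.1(3) has the required properties.

Let $g_1,\dots,g_l$ be the conjugates of $g$. Let $\nu$ be the index of the kernel of the action of $\Gamma$ on this set. The elements $g_i^\nu$ commute with each other and are permuted by conjugation. Hence
$$z=g_1^\nu\cdots g_l^\nu$$
is central. It acts trivially on homology, and $u(z)=l\nu\,u(g)>0$.

The central element $1-z$ annihilates the second page of the spectral sequence
$$\mathrm{Tor}^\Lambda_p(\Lambda_v,H_q(\widetilde L;\mathbb F_2))\Rightarrow H_{p+q}(L;v).$$
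Since $0\le q\le n$, the nonzero element $(1-z)^{n+1}$ annihilates $H_*(L;v)$. If $v(z)\ne0$, then $1-z$ is a unit of $\Lambda_v$, so $H_*(L;v)=0$.

Finally, let $L=L_1\#L_2$. A nontrivial free product has trivial centre, so we may assume $\pi_1(L_2)=1$. For $0<i<n$, the free module $\Lambda\otimes H_i(L_2;\mathbb F_2)$ is then a summand of $H_i(\widetilde L;\mathbb F_2)$. Since $z\neq 1$ acts trivially on it, it is zero. ∎

**Proof of Theorem B.** (1) Take $k=\mathbb Q$. If some $n_g\ne0$, use Lemma 2.1. Otherwise $c_*[L]=0$ rationally by Lemma 3.1(1), and the simplicial volume vanishes by Gromov's mapping theorem [G2].

(2) If $N_L>2$, then $L$ is unobstructed and Lemma 3.1(1) applies.

(3) Here $u$ is proportional to an integral class. Take $z$ from Theorem A and put $K=\ker u$. The subgroup $K\times\langle z\rangle$ has finite index in $\Gamma$, so $K$ is finitely presented.

The automorphism $z$ of the finitely generated group $H_*(\widetilde L;\mathbb Z)$ satisfies an integer polynomial whose leading and constant coefficients are $\pm1$. This polynomial is a unit in both $\mathbb Z[K]((z))$ and $\mathbb Z[K]((z^{-1}))$. As above, $C_*(\widetilde L;\mathbb Z)$ becomes acyclic over both rings.

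By Ranicki's criterion [R], applied to the finite cover with group $K\times\langle z\rangle$, these facts imply that $\widetilde L/K$ is finitely dominated. A closed manifold of dimension at least six with a finitely dominated connected infinite cyclic cover fibres over the circle if an obstruction in its Whitehead group vanishes [Fa, S]. ∎

## 4. Surgery at a double point of zero area

Identify $\mathbb C^n=T^*\mathbb R^n$ using coordinates $x+i\xi$, with $\lambda=-\xi\,dx$ and $\omega=d\lambda$. The *phase* of the Lagrangian plane $U\mathbb R^n$, for $U$ unitary, is $\arg\det U$ modulo $\pi$. The Maslov index of a loop of planes is its variation of phase divided by $\pi$. The graph of a symmetric matrix with eigenvalues $a_j$ has phase $\sum\arctan a_j$.

For transverse Lagrangian planes $P,P'$, choose linear symplectic coordinates with $P=\mathbb R^n$ and $P'=i\mathbb R^n$. The *positive path* from $P$ to $P'$ is $e^{it}\mathbb R^n$, $0\le t\le\pi/2$. Its homotopy class is independent of the choice. For planes that are sums of lines in the coordinate factors, it turns each line counterclockwise through an angle in $(0,\pi)$.

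Let $\iota:L\to\mathbb C^n$ be a Lagrangian immersion with a transverse double point $\iota(a)=\iota(b)$. For a path $\gamma$ in $L$ from $a$ to $b$, define:

- $A(\gamma)=\int_\gamma\iota^*\lambda$;
- $m(\gamma)$, the Maslov index of the loop formed by the tangent planes along $\gamma$ followed by the positive path from $d\iota(T_bL)$ to $d\iota(T_aL)$.

Preceding $\gamma$ by a loop adds the Liouville period of that loop to $A$ and its Maslov index to $m$.

**Theorem E.** *Let $n\ge3$, and let $\iota:L\to\mathbb C^n$ be a Lagrangian immersion of a closed connected manifold whose only self-intersections are transverse double points. Suppose one of them has a path $\gamma$ with*
$$A(\gamma)=0,\qquad 1\le m:=m(\gamma)\le n-1.$$
*Then $L'=L\#(S^m\times S^{n-m})$ has a Lagrangian immersion that agrees with $\iota$ outside a ball of $L$ and whose self-intersections are exactly the other double points of $\iota$. Its Liouville and Maslov classes are the pullbacks of those of $\iota$ under the collapse $L'\to L$.*

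For $m=1$ and $m=n-1$, the change of topology is that of Polterovich's surgery [P]; compare [C, Prop. 3.1] for surfaces. For all other $m$, the fundamental group is unchanged.

We construct a model double point, resolve it explicitly, and then find the model inside $(\mathbb C^n,\iota(L))$.

### 4.1. The model

Write the base coordinates as $(x,t,y)\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}$ and the momenta as $(p,\tau,\eta)$. Let $q(y)=\frac12\sum\epsilon_jy_j^2$, where $\epsilon_j=\pm1$ and exactly $m-1$ signs are positive. For compactly supported functions $h(t)$ and $\kappa(s,p,y)$, put
$$F(s,p,t,y)=t(s^3-s)+s\,q(y)-ps^2+s\,h(t)\kappa(s,p,y).$$
Let $Z_h=\{\partial_sF=0\}\subset\mathbb R^{n+1}$. Define $\iota_h:Z_h\to\mathbb C^n$ by keeping $p,t,y$ and setting
$$x=-\partial_pF,\qquad \tau=\partial_tF,\qquad \eta=\partial_yF.$$
Thus $F$ is a generating function with fibre variable $s$. Whenever $0$ is a regular value of $\partial_sF$, the map $\iota_h$ is an exact Lagrangian immersion with zero Maslov class.

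Set $w=(s,\,2p-3st,\,y)$ and $Q(w)=q(y)-s(2p-3st)$. Then $(t,w)$ are global coordinates on $\mathbb R^{n+1}$, and $Q$ is a quadratic form in $w$ of signature $(m,n-m)$. The equation of $Z_h$ is
$$Q(w)-t+h(t)\,\partial_s(s\kappa)=0.\tag{1}$$

For $h=0$ we have $Z_0\cong\mathbb R^n$, and $\iota_0$ is the proper immersion given by
$$x=s^2,\qquad\tau=s^3-s,\qquad\eta=s\,dq(y).$$
Its only double point has preimages $s=\pm1$, $p=t=y=0$.

Let $\Pi$ be the $(x,\tau)$-plane, which is isotropic. Its preimage under $\iota_0$ is the $s$-axis, and this axis maps to the nodal cubic $(s^2,s^3-s)$. Let $\gamma_0$ be the segment of the axis from $s=-1$ to $s=1$.

**Lemma 4.1.** *The double point of $\iota_0$ is transverse, and $m(\gamma_0)=m$.*

*Proof.* Along the axis, the tangent plane is spanned by
$$2s\,\partial_x+(3s^2-1)\partial_\tau,\qquad(3s^2-1)\partial_p+2s\,\partial_t,\qquad\partial_{y_j}+s\epsilon_j\partial_{\eta_j}.$$
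The first two vectors span $P_s=\ell_s\oplus i\ell_s^\perp\subset\Pi\oplus i\Pi$, where $\ell_s\subset\Pi$ is the tangent line of the cubic. Rotations of $\Pi$ extend to elements of $SU(2)$, so $P_s$ has constant phase. Also $\ell_1\perp\ell_{-1}$, so $P_{-1}=iP_1$. The positive path in this factor therefore contributes $1$.

In the $j$-th remaining factor, the line turns through $\epsilon_j\pi/2$ along $\gamma_0$ and then through $\pi/2$. This contributes $1$ if $\epsilon_j=1$ and $0$ otherwise. The total is $m$, and the two end planes are transverse in every factor. ∎

### 4.2. Resolving the model

Fix a smooth function $\beta:\mathbb R\to[0,1]$ supported in $(-1,1)$, equal to $1$ near $0$, and satisfying $t\beta'(t)\le0$. Require that it take the value $1/2$ at exactly two points, with nonzero derivative there. Put
$$h(t)=2t\,\beta(t/\delta).$$
Then $|h|\le2\delta$, $h'(t)\le2\beta(t/\delta)$, and $|h'|\le C_0$ for a constant $C_0$ independent of $\delta$. Fix $S>0$ with $S^2>C_0+1$.

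Let $0\le\kappa\le1$ be supported in $\{|s|<S+2,\ |p|+|y|<\rho\}$ and equal to $1$ near the segment $\{|s|\le S+1,\ p=y=0\}$. We first choose $\rho$ and $\kappa$, and then take $\delta$ small. Constants in $O(\delta)$ may depend on $\kappa$. Outside the compact set
$$T=\{|t|\le\delta,\ (s,p,y)\in\operatorname{supp}\kappa\},$$
the pairs $(Z_h,\iota_h)$ and $(Z_0,\iota_0)$ coincide.

**Lemma 4.2.** *For small $\delta$, zero is a regular value of $\partial_sF$, and $Z_h$ is obtained from $Z_0$ by a connected sum with $S^m\times S^{n-m}$ performed inside $T$.*

*Proof.* Call a function $e(t)$ *admissible* if $e=-t$ outside a compact subset of $(-\delta,\delta)$ and $|e|\le\delta$ on $[-\delta,\delta]$. Consider equation (1) with $h$ replaced by $e+t$, for any admissible $e$.

For $w$ in a neighbourhood of $0$ independent of $\delta$, the equation reads $Q(w)+e(t)=0$. Elsewhere its $w$-derivative is $dQ+O(\delta)\ne0$. So the hypersurface is regular whenever all zeros of $e$ are simple.

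Two admissible functions with the same number of zeros, all simple, are joined by a path of such functions: first match the zeros by reparametrization, then interpolate linearly. The corresponding hypersurfaces are isotopic within $T$. The function $-t$ has one simple zero, while our function $h(t)-t$ has three.

Choose an admissible family $e_\sigma$, $|\sigma|\le\varepsilon$, that equals $t^2+\sigma$ near $t=0$ and whose only other zero is a simple zero $t_1>0$. Write $Q=|w_+|^2-|w_-|^2$ with $w_+\in\mathbb R^m$. Passing from $\sigma=\varepsilon$ (one zero) to $\sigma=-\varepsilon$ (three zeros) performs a Morse surgery on the sphere
$$\{t=0,\ w_+=0,\ |w_-|^2=\varepsilon\},$$
framed by $\partial_t$ and $\partial_{w_+}$. This sphere bounds the disc
$$\{0\le t\le t_1,\ w_+=0,\ |w_-|^2=e_\varepsilon(t)\}.$$
The vector $\partial_t$ is its inward normal along the boundary, and the vectors $\partial_{w_+}$ frame the whole disc. So the surgery is the trivial one, which is connected sum with $S^{n-m}\times S^m$. ∎

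**Lemma 4.3.** *For small $\delta$, the map $\iota_h$ is injective.*

*Proof.* Suppose $(s_1,p,t,y)$ and $(s_2,p,t,y)$ in $Z_h$ have the same image, with $s_1\ne s_2$. At least one of them lies in $T$, because $\iota_0$ is injective outside $T$. So $|t|\le\delta$. Since $x=s_i^2+O(\delta)$, both $s_i$ are bounded.

Write $[f]=(f(s_1)-f(s_2))/(s_1-s_2)$. Then
$$0=[x]=s_1+s_2+O(\delta),\qquad 0=[\eta]=dq(y)+O(\delta),$$
$$0=[\partial_sF]=3t(s_1+s_2)-2p+O(\delta).$$
Hence $s_1+s_2$, $y$ and $p$ are all $O(\delta)$. Consequently
$$0=[\tau]=s_1^2-1+h'(t)[s\kappa]+O(\delta).$$

If $|s_1|\ge S$, then $s_1$ and $s_2$ have opposite signs, so $0\le[s\kappa]\le1$. The right side is then at least $S^2-1-C_0-O(\delta)>0$, a contradiction. Thus $|s_1|<S$, and both points lie in the open region where $\kappa\equiv1$.

In that region the error terms above vanish. We get $s_2=-s_1$, $y=0$ and $p=0$. With $x=s_1^2>0$, the equations $[\tau]=0$ and $\partial_sF=0$ become
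$$x-1+h'(t)=0,\qquad t(3x-1)+h(t)=0.$$
If $t=0$, the first gives $x=-1$. If $t\ne0$, they give
$$3x=1-2\beta(t/\delta)\le1-h'(t)=x.$$
Both contradict $x>0$. ∎

Let $I$ be the segment $|s|\le S+2$ of the axis, and put
$$R=\{-1\le x\le(S+2)^2,\ |\tau|\le(S+2)^3+C_0(S+2)\}\subset\Pi.$$
These sets do not depend on $\rho$ or $\delta$, and $\iota_0^{-1}(R)=I$. The formulas for $\iota_h$ give the following control on the support.

**(∗)** *By taking $\rho$ and then $\delta$ small, we can place $T\cap Z_0$ in any given neighbourhood of $I$, and $\iota_h(T\cap Z_h)$ in any given neighbourhood of $R$ in $\mathbb C^n$.*

### 4.3. Finding the model

We use Gromov's relative h-principle for isotropic immersions into the contact manifold $\mathbb C^n\times\mathbb R$ [EM, Ch. 16]. After projection to $\mathbb C^n$ it reads as follows.

**(H)** *Let $X$ be a compact manifold of dimension at most $n$ and $K\subset X$ a subcomplex, possibly empty. Let $\Theta:TX\to\mathbb C^n$ be fibrewise linear and injective, with isotropic images. Suppose that near $K$ we have $\Theta=de_0$ with $e_0^*\lambda$ exact. Then there is an immersion $e:X\to\mathbb C^n$ with $e^*\lambda$ exact and $e=e_0$ near $K$. Moreover $de$ is homotopic to $\Theta$ through such bundle maps, relative to a neighbourhood of $K$.*

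**Lemma 4.4.** *Under the hypotheses of Theorem E, there are a convex neighbourhood $U$ of $R$ in $\mathbb C^n$, a symplectic embedding $\psi:U\to\mathbb C^n$, and a diffeomorphism $j:\iota_0^{-1}(U)\to\iota^{-1}(\psi(U))$ with $\iota j=\psi\iota_0$.*

*Proof.* Put $K=\iota_0(I)\subset R$. It is a loop with two tails.

*Step 1: near $K$.* All transverse Lagrangian double points are locally symplectomorphic. So we can define $\psi$ near the node, taking the branches at $s=-1$ and $s=1$ to those at $a$ and $b$. This defines $j$ near $s=\pm1$.

The parity of $m(\gamma)$ records whether transport of orientations along $\gamma$ agrees with transport along the positive path. The differential of $\psi$ preserves positive paths, and $m(\gamma)=m(\gamma_0)$. Hence the two germs of $j$ are compatible with transport of orientations along $\gamma_0$ and $\gamma$.

Since $n\ge3$, these germs extend to an embedding $j$ of a neighbourhood of $I$, such that $j\gamma_0$ is homotopic to $\gamma$ and the image avoids the preimages of all other double points. The relative Weinstein neighbourhood theorem extends $\psi$ symplectically to a neighbourhood of $K$, with $\iota j=\psi\iota_0$. After shrinking this neighbourhood, its image meets no other part of $\iota(L)$.

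*Step 2: over $R$.* If the loop $d\psi|_K$ has class $\nu\in\pi_1\mathrm{Sp}(2n)=\mathbb Z$, then $m(\gamma)=m(\gamma_0)+2\nu$. So $\nu=0$, and $d\psi$ extends from a neighbourhood of $K$ in $R$ to a map $\Theta:R\to\mathrm{Sp}(2n)$.

Near $K$ in $\Pi$, the form $\psi^*\lambda$ is closed. Its period around the loop is $A(\gamma)=0$, so it is exact. By (H), there is an isotropic immersion $e:R\to\mathbb C^n$ equal to $\psi$ near $K$, with $de$ homotopic to $\Theta|_{TR}$ relative to a neighbourhood of $K$.

We have $2+2<2n$ and $2+n<2n$. So small Hamiltonian perturbations of local sheets of $e$, away from $K$, make $e$ an embedding with $e^{-1}(\iota(L))=K$. Lifting the homotopy of isotropic frames to $\mathrm{Sp}(2n)$, we may assume that $\Theta|_{TR}=de$, still with $\Theta=d\psi$ near $K$.

*Step 3: near $R$.* Extend $e$ to a smooth embedding of a neighbourhood of $R$ that equals $\psi$ near $K$ and has differential $\Theta$ along $R$. Moser's argument makes it symplectic without changing it on $R$ or near $K$.

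Away from a neighbourhood of $K$, the rectangle $R$ misses the closed set $\iota_0(Z_0)$, and its image misses $\iota(L)$. Therefore any sufficiently small convex neighbourhood $U$ of $R$ has the required property. ∎

**Proof of Theorem E.** Choose a closed ball $O\subset\iota_0^{-1}(U)$ containing $I$ in its interior. By (∗), we can arrange that $T\cap Z_0\subset\operatorname{int}O$ and $\iota_h(T\cap Z_h)\subset U$. Replace the ball $j(O)\subset L$ by
$$O'=(O\setminus T)\cup(Z_h\cap T),$$
and map $O'$ to $\mathbb C^n$ by $\psi\iota_h$.

By Lemma 4.2, the new manifold is $L\#(S^m\times S^{n-m})$. By Lemmas 4.3 and 4.4, the new immersion is injective over $\psi(U)$. It is unchanged elsewhere.

On loops outside $O'$, the Liouville and Maslov classes are unchanged. On loops in $O'$ they vanish, because they vanish for $\iota_h$ and $U$ is contractible. These two kinds of loops generate $H_1(L')$. ∎

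## 5. Proofs of Theorems C and D

**Proposition 5.1.** *Let $V\subset\mathbb R^n$, $n\ge 3$, be a compact connected smooth domain. Let $u:\pi_1(V)\to\mathbb Z$ be surjective, and let $N\ge2$ be even. Let $f:V\to[0,\infty)$ be a Morse function with $\partial V=f^{-1}(0)$ a regular level. Suppose that every critical point $x$ satisfies*
$$f(x)\in N\mathbb Z,\qquad 1\le m_x:=\operatorname{ind}(x)+1-f(x)\le n-1.$$
*Let $W$ be the double of $V$. Then the connected sum of $W$ with one copy of $S^{m_x}\times S^{n-m_x}$ for each critical point has a Lagrangian embedding in $\mathbb C^n$. Its Liouville and Maslov classes both equal the pullback of $Nu$. In particular it is monotone.*

*Proof. Step 1: immersing the double in $T^*V$.* We use the standard two-sheeted front with a cusp edge. Write $W=\{(x,\sigma)\in V\times\mathbb R:\sigma^2=f(x)\}$. Choose $\varrho$ with $\varrho(t)=t^{3/2}$ near $0$, $\varrho(t)=t/2$ for $t\ge1$, and $\varrho'>0$ for $t>0$. Put $\varphi=\varrho\circ f$ and
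$$\iota_1(x,\sigma)=(x,\ \operatorname{sign}(\sigma)\,d\varphi(x)).$$
Near $\sigma=0$ this is $(x,\frac32\sigma\,df)$, so $\iota_1$ is a smooth exact Lagrangian immersion. Its double points are transverse and lie over the critical points of $f$.

Let $a_j$ be the eigenvalues of $\operatorname{Hess}\varphi$. As we approach $\partial V$, one of them tends to $+\infty$ and the others tend to $0$. Hence the formulas
$$\theta=\sum\arctan a_j\quad(\sigma>0),\qquad\theta=\pi-\sum\arctan a_j\quad(\sigma<0)$$
define a continuous real-valued phase on $W$. So $\iota_1$ has zero Maslov class.

For a critical point $x$, let $\gamma_x$ run from $x$ to $\partial V$ on the sheet $\sigma>0$ and return over the same path on the sheet $\sigma<0$. The phase changes along it by $\pi-2\sum\arctan a_j$. The positive path back to the first sheet adds $2\arctan a_j$ for each $a_j>0$, and $\pi+2\arctan a_j$ for each $a_j<0$. Therefore
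$$A(\gamma_x)=2\varphi(x)=f(x),\qquad m(\gamma_x)=\operatorname{ind}(x)+1.\tag{2}$$

*Step 2: twisting by $u$.* Represent $u$ by a map $\zeta:V\to S^1\subset\mathbb C$. Apply (H) to $\Theta=\operatorname{diag}(\zeta^{N/2},1,\dots,1)|_{\mathbb R^n}$. This gives an exact Lagrangian immersion of $V$ in $\mathbb C^n$ with Maslov class $Nu$.

Generically it has finitely many double points. Since $V$ is connected with nonempty boundary, we can isotope $V$ into its interior so as to miss their preimages. We obtain an exact Lagrangian embedding of $V$ with Maslov class $Nu$. Extend it to a symplectic embedding $\Psi$ of a neighbourhood of the zero section of $T^*V$.

Let $\alpha$ be a closed one-form in the class $-Nu$. Fix a disc bundle in $T^*V$ containing $\iota_1(W)$. For small $\varepsilon>0$,
$$\Phi(x,\xi)=\varepsilon^{-1/2}\,\Psi\big(x,\varepsilon(\xi+\alpha_x)\big)$$
is a symplectic embedding of this disc bundle in $\mathbb C^n$.

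The closed form $\Phi^*\lambda-\lambda$ has class $-[\alpha]=Nu$, and $d\Phi$ changes Maslov indices by $Nu$. So the Liouville and Maslov classes of $\iota=\Phi\iota_1$ both equal the pullback of $Nu$. The loops $\iota_1\gamma_x$ are contractible in the disc bundle, so (2) also holds for $\iota$.

*Step 3: removing the double points.* Precede $\gamma_x$ by a loop on which $u$ takes the value $-f(x)/N$. The resulting path has $A=0$ and $m=m_x$.

Apply Theorem E to the double points one at a time. The paths belonging to the remaining double points can be moved off the modified ball, so their values of $A$ and $m$ do not change. The result is the required embedding. ∎

**Proof of Theorem C.** Embed a finite presentation complex of $G$ in $\mathbb R^n$, and let $V$ be a smooth regular neighbourhood. It has one 0-handle and otherwise only 1-handles and 2-handles. Turning this decomposition upside down gives a Morse function $f$ with the following critical points.

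| Handle | Index of $f$ | Value of $f$ | $m_x$ |
|---|---|---|---|
| 0-handle | $n$ | $3N$ | $n+1-3N$ |
| 1-handle | $n-1$ | $2N$ | $n-2N$ |
| 2-handle | $n-2$ | $N$ | $n-1-N$ |

Since $n\ge3N+1$, every $m_x$ lies in $[2,n-2]$. So Proposition 5.1 applies, and all the added summands are simply connected.

The domain $V$ is built from a collar of $\partial V$ by attaching handles of index at least three. Hence $\pi_1(\partial V)\cong\pi_1(V)$, and $\pi_1(W)=G$. The manifold $W$ and the sphere products are hypersurfaces in $\mathbb R^{n+1}$, so their connected sum is stably parallelizable.

The final assertion follows by taking $N=2$ and using Gromov's theorem that $b_1(L)>0$. ∎

**Proof of Theorem D.** Take $N=2$. Let $V\subset\mathbb R^n$ be a ball with $r$ 1-handles, and let $u$ be any surjection $\pi_1(V)\to\mathbb Z$. Then $W=\#^r(S^1\times S^{n-1})$.

Choose $f$ with one maximum, of value $4$, and $r$ critical points of index $n-1$, of value $2$. The corresponding values of $m_x$ are $n-3$ and $n-2$. Both lie in $[1,n-1]$ for $n\ge4$. Proposition 5.1 gives a monotone embedding of $L_{n,r}$.

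Every infinite cyclic cover of $L_{n,r}$ contains infinitely many disjoint punctured copies of $S^2\times S^{n-2}$. Their 2-spheres are independent in homology, as one sees by intersecting with the dual spheres. So no such cover has finitely generated homology, and $L_{n,r}$ does not fibre over the circle. ∎
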